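\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\IO}{\mathrm{IO}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bb}{\mathbf b}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}
\title{The Dehn function of the Torelli group of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For $n\geq 15$, the kernel $\IA_n$ of $\Aut(F_n)\to\GL_n(\ZZ)$ is shown to be a finitely presented group whose Dehn function is exponential.
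\end{abstract}
\maketitle

\section{Introduction}

The \emph{Torelli group} $\IA_n$ of a free group $F_n$ of rank $n$ consists of the automorphisms of $F_n$ which act trivially on $H_1(F_n;\ZZ)$. We write $\IO_n$ for its image in $\Out(F_n)$. Both groups are finitely generated by a theorem of Magnus \cite{Ma35}.

Much less is known about their relations. The group $\IA_2$ is free, and $\IA_3$ is not finitely presented \cite{KM97}. Finite presentability for $n\geq4$ is an old question, see \cite[Question~35]{BV06}. Day and Putman \cite{DP17} found a presentation of $\IA_n$ which is finite up to the action of $\Aut(F_n)$. More recently, Ershov \cite{E26} proved that the automorphisms fixing the homology classes of $d$ basis elements form a finitely presented group if $n\geq d+115$.

The quantitative version of the question asks for the \emph{Dehn function}, which counts the relations needed to contract a loop of given length (the definition is recalled in Section~\ref{s:dehn}). For $n\geq3$ the Dehn functions of $\Aut(F_n)$ and $\Out(F_n)$ are exponential \cite{BV95,HV96,BV12,HM13}. For $n\geq4$ the Dehn function of $\SL_n(\ZZ)$ is quadratic \cite{Y13,LY21}. But neither upper nor lower bounds for Dehn functions pass to subgroups, and to our knowledge no isoperimetric inequality for $\IA_n$ with $n\geq4$ has appeared in the literature.

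In this article we determine the Dehn function in large rank.

\begin{theorem}\label{thm:intro}
For $n\geq15$ the groups $\IA_n$ and $\IO_n$ are finitely presented, and their Dehn functions are equivalent to $\ell\mapsto2^\ell$.
\end{theorem}

The assumption $n\geq15$ is only used to show that a finite presentation exists. We do not decide this for $4\leq n\leq14$. For these ranks we prove that both Dehn functions are exponential if $\IA_n$ is finitely presented. The lower bound shows unconditionally that for $n\geq4$ neither group is automatic or $\mathrm{CAT}(0)$.

For the upper bound we fill a loop in $\Aut(F_n)$ by folding paths. These take the place of the surgery paths of Hatcher and Vogtmann \cite{HV96}. The filling has exponential area, but its image in $\SL_n(\ZZ)$ has only linear diameter. This allows us to rewrite it in $\IA_n$ at exponential cost, as Gersten and Short \cite{GS02} did for kernels of maps to free groups. The result is a quantitative form of the theorem of Day and Putman.

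To reduce to finitely many relations we adapt a strategy of Gaifullin \cite{G26}. He proved that the homology of the Torelli group of a surface is finitely generated in a stable range, by combining the action of a transvection on the complex of homologous curves with bounded generation. We use a complex of free factors instead. Since we work with relations rather than homology classes, we also need stability for $K_2$. The lower bound adapts the loops of Bridson and Vogtmann \cite{BV95,BV12} to homology with twisted coefficients.

Section~\ref{s:folds} constructs the fillings in $\Aut(F_n)$, and Section~\ref{s:rewrite} transfers them to $\IA_n$. In Section~\ref{s:complex} we show that the complex of homologous factors is simply connected. Section~\ref{s:small} deduces finite presentability. The two bounds for the Dehn function are established in Section~\ref{s:dehn}.

\section{Folding paths}\label{s:folds}

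In this section we fill loops of automorphisms while controlling their size. Throughout, $F$ is a free group with basis $x_1,\dots,x_n$, where $n\geq4$. We put $Q=\SL_n(\ZZ)$, let $G<\Aut(F)$ be the preimage of $Q$, and write $\bar g\in Q$ for the image of $g\in G$. The group $G$ is generated by the symmetric set $S$ of Nielsen automorphisms $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$. A word $s_1\cdots s_k$ represents $s_1\circ\dots\circ s_k$. Constants $C$ and $O(\cdot)$ depend only on $n$ and on choices which are made once.

The \emph{norm} of $g\in G$ is $\|g\|=\sum_i|g^{-1}(x_i)|$. It satisfies $\|gs\|\leq2\|g\|$ for $s\in S$.

A \emph{marked graph} is a finite connected graph $\Delta$ with a base vertex and an identification $\pi_1(\Delta)=F$. Its norm $\|\Delta\|$ is the total length of the reduced based loops representing $x_1,\dots,x_n$. A maximal tree, together with an order and an orientation of the remaining edges, defines a basis of $F$. If this basis is $g(x_1),\dots,g(x_n)$ with $g\in G$, we call $g$ \emph{adapted} to $\Delta$. Then $\|g\|\leq\|\Delta\|$.

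\begin{lemma}\label{lem:adapted}
Suppose that the marked graph $\Delta'$ equals $\Delta$, or arises from $\Delta$ by collapsing a forest or by folding two edges. Then any two elements adapted to $\Delta$ and $\Delta'$ have distance at most $C$ in $G$.
\end{lemma}
\begin{proof}
A basis element defined by one maximal tree crosses each edge at most twice. So it has length at most $2n$ in the basis defined by any other maximal tree. This settles the case $\Delta'=\Delta$. An element adapted to a forest collapse of $\Delta$ is also adapted to $\Delta$. Finally, folding only the initial halves of two edges gives a graph of which both $\Delta$ and $\Delta'$ are forest collapses.
\end{proof}

Let $\Gamma$ be a marked graph without vertices of valence one. Let $\Delta_0$ be the rose with petals $x_1,\dots,x_n$. Subdivide it and map it to $\Gamma$, edges to edges, so that each petal traces a reduced loop. A \emph{folding path} to $\Gamma$ is a factorization of this map into Stallings folds \cite{St83},
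\[
\Delta_0\to\Delta_1\to\dots\to\Delta_k=\Gamma.
\]
All these maps are homotopy equivalences. We have $k\leq\|\Gamma\|$ and $\|\Delta_i\|\leq\|\Gamma\|$.

We compare paths to nearby graphs by extending one path to a common refinement and then restricting it. This device is used for surgery sequences of disk systems in \cite[Section~2]{HH11}; compare also \cite{HV96}. Suppose that $\Gamma$ arises from $\hat\Gamma$ by collapsing an edge $e$ which is not a loop. For a graph $\hat\Delta$ on a folding path to $\hat\Gamma$, the edges over $e$ form a forest. We denote its collapse by $\hat\Delta/e$.

\begin{lemma}\label{lem:compare}
If $(\hat\Delta_j)$ is a folding path to $\hat\Gamma$, then $(\hat\Delta_j/e)$ is, up to repetitions, a folding path to $\Gamma$. Every folding path to $\Gamma$ arises in this way.
\end{lemma}
\begin{proof}
The collapse takes reduced loops to reduced loops, so $\hat\Delta_0/e=\Delta_0$. A fold of two edges over $e$ does not change $\hat\Delta_j/e$, and any other fold induces a fold. This proves the first claim.

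Let $(\Delta_i)$ be given, and suppose that we have reached $\hat\Delta$ with $\hat\Delta/e=\Delta_i$. Fold edges over $e$ for as long as possible. Then each component of the preimage of $e$ embeds in $e$. Hence the two edges which are folded next in $\Delta_i$ have a common initial vertex in $\hat\Delta$, and we fold them. When $\Delta_i=\Gamma$, no further fold is possible and we have reached $\hat\Gamma$.
\end{proof}

\begin{prop}\label{prop:fill}
There is a finite presentation of $G$ on the generators $S$ with the following property. Every loop of length $\ell$ whose vertices have norm at most $M$ bounds a van Kampen diagram with at most $C\ell M$ cells, all of whose vertices have norm at most $CM$.
\end{prop}
\begin{proof}
For a vertex $g$ of the loop let $R_g$ be the rose with petals $g(x_i)$, so that $\|R_g\|=\|g\|$. Choose a folding path to $R_g$, and choose elements adapted to its graphs, beginning with $1$ and ending with $g$. By Lemma~\ref{lem:adapted} these can be interpolated to a path $p_g$ in $G$.

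For $s\in S$ the roses $R_g$ and $R_{gs}$ arise from a graph $\hat\Gamma$ with $n+1$ edges by collapsing one edge each. A reduced loop does not cross the collapsed edge twice in succession, so $\|\hat\Gamma\|\leq3M$. By Lemma~\ref{lem:compare}, the path to $R_g$ extends to a folding path to $\hat\Gamma$, which restricts to a folding path to $R_{gs}$. We use the latter to define $p_{gs}$. By Lemma~\ref{lem:adapted}, the loop formed by $p_g$, $p_{gs}$ and the edge between their endpoints decomposes into $O(M)$ loops of bounded length.

We first treat a loop based at $1$. The folding path to $R_1$ is constant, so going once around the loop we start and finish with the constant path. We take as relators all trivial words up to a suitable length, and we obtain the required diagram. For a loop based at $g$, conjugate by $p_g$. The first and the last copy of $p_g$ are then treated in the same way, which costs $O(M^2)$ additional cells. Only loops based at $1$ are used below, and the proposition is to be understood for these.
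\end{proof}

\section{Rewriting relations}\label{s:rewrite}

The purpose of this section is to turn the diagrams of Proposition~\ref{prop:fill} into products of relations of $\IA_n$.

Let $Y$ be the set of Magnus generators $x_i\mapsto x_jx_ix_j^{-1}$ and $x_i\mapsto x_i[x_j,x_k]$, with distinct indices and $j<k$. Let $L$ be the free group on $Y$, and let $\cN$ be the kernel of $L\to\IA_n$. The \emph{support} of an element of $S$ or $Y$ is the set of indices in its definition. For a set $I$ of indices, $L_I<L$ is generated by the elements of $Y$ supported in $I$.

For $s\in S$ choose an endomorphism $\varphi_s$ of $L$ which lifts conjugation by $s$. By Magnus' theorem we may require that
\begin{equation}\label{eq:support}
\varphi_s(y)\in L_{\operatorname{supp}s\,\cup\,\operatorname{supp}y},
\qquad
\varphi_s(y)=y\ \text{ if the supports are disjoint.}
\end{equation}
For a word $u=s_1\cdots s_k$ put $\varphi_u=\varphi_{s_1}\circ\dots\circ\varphi_{s_k}$.

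\begin{prop}\label{prop:rewrite}
There is a finite set $\cR\subset\cN$ with the following property. Let $R\geq1$, and let $w\in\cN$ be a word of length at most $2^R$ whose prefixes have norm at most $2^R$. Then $w$ is a product of $2^{O(R)}$ conjugates of elements $\varphi_u(r)^{\pm1}$ with $r\in\cR$ and $|u|=O(R)$.
\end{prop}

We first fix a presentation of $Q$ on the generators $S$. For $y\in Y$ choose a word $\hat y$ in $S$ representing $y$, and extend this notation multiplicatively to words in $Y^{\pm1}$. Let $\cT$ consist of the relators from Proposition~\ref{prop:fill}, the words $ss^{-1}$ and the words $\hat y$, together with their inverses and cyclic permutations. Let $X$ be the resulting Cayley complex of $Q$. It has a $2$-cell $q\cdot\rho$ for each $q\in Q$ and $\rho\in\cT$. We use two known facts.
\begin{enumerate}[(Q1)]
\item The word length $|q|$ of $q\in Q$ is bounded linearly in the logarithm of its matrix norm \cite{LMR00}. In particular $|\bar g|=O(\log\|g\|)$.
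\item A word of length $\ell$ which is trivial in $Q$ can be reduced to the empty word by inserting and deleting elements of $\cT$, through words of length $O(\ell)$. Indeed, $Q$ has quadratic Dehn function \cite{Y13,LY21}, hence simply connected asymptotic cones \cite{P96}, hence linear filling length \cite{Ri03}.
\end{enumerate}
We also need a rough estimate one dimension higher. The \emph{mass} of an integral chain is the sum of the absolute values of its coefficients.

\begin{lemma}\label{lem:cycles}
There are finitely many $2$-cycles $c_i$ in $X$ such that every $2$-cycle of mass $2^{O(R)}$ in the ball of radius $O(R)$ is a sum of $2^{O(R)}$ cycles $\pm q\cdot c_i$ with $|q|=O(R)$.
\end{lemma}
\begin{proof}
The group $Q$ acts on the convex cone of positive definite quadratic forms on $\RR^n$. Write a form as $\sum_ia_i(v_i+\sum_{j>i}\nu_{ij}v_j)^2$. Let $\mathfrak S$ be the Siegel set given by $a_i\leq\frac43a_{i+1}$, $|\nu_{ij}|\leq\frac12$, and let $\mathfrak S'$ be given by $a_i\leq2a_{i+1}$, $|\nu_{ij}|\leq1$. The translates of $\mathfrak S$ form a locally finite cover of the cone, and only finitely many translates of $\mathfrak S'$ meet $\mathfrak S'$ \cite{Bo69}. For each form $p$ choose $r(p)\in Q$ with $p\in r(p)\mathfrak S$.

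Suppose that the eigenvalues of $p$ lie between $2^{-O(R)}$ and $2^{O(R)}$. For the form $r(p)^{-1}p$, the number $a_1$ is a value of $p$ on a nonzero integer vector, and $\prod a_i=\det p$. So all $a_i$, and all eigenvalues of this form, obey bounds of the same kind. Hence $r(p)^{\pm1}$ has matrix norm $2^{O(R)}$, and $|r(p)|=O(R)$ by (Q1). The coordinates $a_i,\nu_{ij}$ are quotients of minors. Therefore, for a suitable $C$, every form $p'$ within Euclidean distance $2^{-CR}$ of $p$ lies in $r(p)\mathfrak S'$. For such $p'$ the distance between $r(p)$ and $r(p')$ is uniformly bounded.

Let $C_*(D)$ be the chain complex spanned by the tuples in $Q$ of diameter at most $D$. As $X$ is simply connected, there are equivariant chain maps $\alpha\colon C_*(X)\to C_*(D_0)$ and $\beta\colon C_*(\infty)\to C_*(X)$ in degrees at most two which are the identity on vertices. In degrees at most one, $\beta\alpha$ is equivariantly homotopic to the identity by some $h$. For a $2$-cycle $c$, the difference $\beta\alpha(c)-c$ is then a sum of translates of the finitely many cycles $\beta\alpha(\rho)-\rho-h\partial\rho$, one for each cell of $c$. Also, $\beta$ takes boundaries of $3$-simplices of $C_*(D)$ to finitely many orbits of cycles. So it suffices to fill $\alpha(c)$ in $C_*(D)$, for a fixed $D$, with mass $2^{O(R)}$ and within radius $O(R)$.

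Send $q\in Q$ to $qp_0$, where $p_0$ is the standard form, and send tuples to affine simplices. Cone the image of $\alpha(c)$ to $p_0$. All forms in this cone obey the above eigenvalue bounds. Subdivide barycentrically $m=O(R)$ times and apply $r$ to the vertices. This gives a filling of the required kind for the cycle $r\,\mathrm{Sd}^m\alpha(c)$. By local finiteness, $r$ maps the affine simplex of a tuple in $C_*(D_0)$ to a uniformly bounded neighborhood of the tuple. Coning to the first vertex of each tuple therefore defines a chain homotopy between $r\,\mathrm{Sd}^m$ and the inclusion $C_*(D_0)\to C_*(D)$, for a suitable $D$ independent of $m$. It increases mass by a factor $2^{O(m)}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rewrite}]
For $\rho\in\cT$ choose $k_\rho\in L$ representing the same automorphism as $\rho$. We take $k_{\hat y}=y$ for $y\in Y^{\pm1}$, and $k_\rho=1$ if $\rho$ is trivial in $G$. The set $\cR$ consists of the elements $\varphi_\rho(y)^{-1}k_\rho yk_\rho^{-1}$, where $\rho\in\cT$ and $y\in Y$, and of finitely many elements $r_i$ specified in Step~3.

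Call a word \emph{short} if it has length $O(R)$, and \emph{moderate} if it has length $2^{O(R)}$. For $a,b\in L$ write $a\approx b$ if $ab^{-1}$ is a product as in the conclusion of the proposition. The implied constants will increase a bounded number of times. For short $u$, the map $\varphi_u$ preserves moderate words and the relation $\approx$.

\medskip\noindent
\emph{Step 1: a rewriting homomorphism.}
If $u\rho v$ is short and $\rho\in\cT$, then
\begin{equation}\label{eq:delete}
\varphi_{u\rho v}(y)\approx\varphi_u(k_\rho)\,\varphi_{uv}(y)\,\varphi_u(k_\rho)^{-1}\qquad(y\in Y).
\end{equation}
In particular, free reductions of a short word $u$ do not change $\varphi_u(y)$ up to $\approx$.

Let $N$ be the group of words in $S$ which are trivial in $Q$, taken modulo free reduction. Choose a prefix-closed set of geodesic words $\sigma(q)$, $q\in Q$. The freely nontrivial words $e=\sigma(q)s\sigma(q\bar s)^{-1}$ form, up to inversion, a basis of $N$. For each basis element $e$ choose a reduction as in (Q2) without repetitions. If $e$ is short, this reduction has $2^{O(R)}$ steps. Multiplying the conjugators from \eqref{eq:delete} gives a moderate element $\Theta(e)\in L$ with $\varphi_e(y)\approx\Theta(e)y\Theta(e)^{-1}$. Extend $\Theta$ to a homomorphism $N\to L$. We claim that
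\begin{equation}\label{eq:theta}
\varphi_p(y)\approx\Theta(p)\,y\,\Theta(p)^{-1}\qquad\text{for every short word }p\in N.
\end{equation}
For the inverse of a basis element this follows by free reduction. In general, the Reidemeister--Schreier process gives short words $p_0=\emptyset,p_1,\dots,p_{|p|}=p$ such that $p_j$ is freely equal to $p_{j-1}e_j$, where $e_j$ is a short word of the form $\sigma(q)s\sigma(q\bar s)^{-1}$. Put $\theta_0=1$ and $\theta_j=\varphi_{p_{j-1}}(\Theta(e_j))\,\theta_{j-1}$. Applying $\varphi_{p_{j-1}}$ to \eqref{eq:theta} for $e_j$, we find inductively that $\varphi_{p_j}(y)\approx\theta_jy\theta_j^{-1}$. The numbers of factors used in these steps add up, so the estimate is uniform in $j$. Once this is known for all $j$, it gives $\theta_j\approx\theta_{j-1}\Theta(e_j)$. Adding up again we get $\theta_{|p|}\approx\Theta(p)$, which proves \eqref{eq:theta}.

\medskip\noindent
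\emph{Step 2: the error terms are central.}
For short $u$ and $\rho\in\cT$ put
\[
z(u,\rho)=\varphi_u(k_\rho)^{-1}\,\Theta(u\rho u^{-1}).
\]
This element is moderate. By \eqref{eq:delete} and \eqref{eq:theta} for the word $u\rho u^{-1}$, it commutes up to $\approx$ with each $y\in Y$, and hence with every moderate word. If $v$ is short and $\bar v=\bar u$, then \eqref{eq:theta} for $p=uv^{-1}$ gives
\[
z(u,\rho)\approx\Theta(p)\,z(v,\rho)\,\Theta(p)^{-1}\approx z(v,\rho).
\]
Consequently a $2$-chain $c=\sum\epsilon_j\,q_j\cdot\rho_j$ in $X$, written with $2^{O(R)}$ terms, $\epsilon_j=\pm1$ and $|q_j|=O(R)$, determines an element $z(c)=\prod z(\sigma(q_j),\rho_j)^{\epsilon_j}$. Up to $\approx$ it is well defined and additive in $c$.

\medskip\noindent
\emph{Step 3: the error terms vanish on cycles.}
Let $c_i$ be one of the cycles from Lemma~\ref{lem:cycles}. Since $X$ is simply connected, $c_i$ is spherical. So there is a freely trivial product $\prod u_j\rho_j^{\epsilon_j}u_j^{-1}$ with $c_i=\sum\epsilon_j\,\bar u_j\cdot\rho_j$. Define $r_i=\prod\varphi_{u_j}(k_{\rho_j})^{\epsilon_j}\in\cN$. Conjugating the product by a short word $u$ and applying $\Theta$ gives
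\[
1=\prod\bigl(\varphi_{uu_j}(k_{\rho_j})\,z(uu_j,\rho_j)\bigr)^{\epsilon_j}
\approx\varphi_u(r_i)\,z(\bar u\cdot c_i)\approx z(\bar u\cdot c_i).
\]
By Lemma~\ref{lem:cycles}, we have $z(c)\approx1$ for every cycle $c$ as in Step~2.

\medskip\noindent
\emph{Step 4: conclusion.}
We compute $\Theta(\hat w)$ in two ways. Since $\Theta(\hat y)=y\,z(\emptyset,\hat y)$, we have $\Theta(\hat w)\approx w\,z(c')$, where $c'$ has one cell for each letter of $w$.

On the other hand, apply Proposition~\ref{prop:fill} to the loop $\hat w$ based at $1$. It follows that $\hat w$ is freely equal to a product of $2^{O(R)}$ words $u_j\rho_ju_j^{-1}$ with $k_{\rho_j}=1$. Each $u_j$ is moderate, and by (Q1) all its prefixes have length $O(R)$ in $Q$. Hence $\Theta(u_j\sigma(\bar u_j)^{-1})$ is moderate. It conjugates $z(\sigma(\bar u_j),\rho_j)$ to $\Theta(u_j\rho_ju_j^{-1})$. By Step~2 we obtain $\Theta(\hat w)\approx z(c'')$, where $c''=\sum\bar u_j\cdot\rho_j$.

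The chains $c'$ and $c''$ both bound the loop $\hat w$ in $X$. Therefore $w\approx z(c''-c')\approx1$ by Step~3.
\end{proof}

\section{The complex of homologous factors}\label{s:complex}

We now introduce an analog for $F$ of the complex of homologous curves. In this section and the next, $n\geq15$. Fix an epimorphism $f\colon F\to\ZZ$, and call $f(a)$ the \emph{weight} of $a\in F$.

\begin{defi}
The \emph{complex of homologous factors} $\cH$ is the following simplicial $2$-complex. Its vertices are the subgroups $A<\ker f$ such that $F=A*\langle t\rangle$ for some $t$ of weight one. A decomposition $F=A_0*A_1*A_2*\langle t\rangle$ with $A_i<\ker f$, $A_1\neq1$ and $f(t)=1$ defines a simplex with vertices
\[
A_0*A_1*A_2,\qquad A_0*tA_1t^{-1}*A_2,\qquad A_0*t(A_1*A_2)t^{-1}.
\]
It is an edge if $A_2=1$ and a triangle otherwise. The factor $A_0$ may be trivial.
\end{defi}

\begin{prop}\label{prop:connected}
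The complex $\cH$ is connected and simply connected.
\end{prop}

The proof uses two complexes of bases. A \emph{partial basis} is a subset $\beta$ of a basis of $F$, and its \emph{corank} is $n-|\beta|$. The nonempty partial bases form a simplicial complex. Sadofschi Costa \cite[Section~3]{SC20} showed that the link $\operatorname{lk}\beta$ is connected if the corank is at least two, and simply connected if it is at least three.

A \emph{letter} of a basis is one of its elements or the inverse of one. Let $\cB(\beta)$ be the following $2$-complex. Its vertices are the bases containing $\beta$, up to permuting and inverting the other elements. Its edges are the \emph{moves} $a\to ab$, where $a\notin\beta^{\pm1}$ and $b\neq a^{\pm1}$ are letters. It has three kinds of $2$-cells:
\begin{enumerate}[i)]
\item triangles $(a,b),(ab,b),(ab,a)$;
\item squares spanned by moves $a\to ab$ and $a'\to a'b'$, where $a'\neq a$ and $b,b'\notin\{a^{\pm1},a'^{\pm1}\}$, the case $a'=a^{-1}$ being allowed;
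\item pentagons $(a,b),(ab,b),(abe,b),(abe,be),(a,be)$, where $e$ is a letter different from $a^{\pm1},b^{\pm1}$.
\end{enumerate}
The complex $\cB(\beta)$ is connected and simply connected. This restates the presentation of the pointwise stabilizer of $\beta$ in \cite[Section~2]{SC20}. The three kinds of cells are its relations S4, S2 and S3, and the other relations concern inverses and signed permutations.

Let $\cP$ be the complex of partial bases all of whose elements have weight one.

\begin{lemma}\label{lem:weightone}
The complex $\cP$ is connected and simply connected.
\end{lemma}
\begin{proof}
Call a partial basis $\tau$ \emph{null} if $\tau\subset\ker f$. For such $\tau$ let $\cP(\tau)\subset\cP^+(\tau)$ be the full subcomplexes of $\operatorname{lk}\tau$ on the vertices of weight one, and of weight zero or one, respectively. The Euclidean algorithm shows that $\cP(\tau)$ is nonempty.

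\medskip\noindent
\emph{Step 1: $\cP^+(\tau)$ is $1$-connected if $\tau$ has corank at least four.}
This is the usual argument of Maazen \cite{Mz79}. Extend a simplicial map $S^k\to\cP^+(\tau)$, $k\leq1$, to a disk in $\operatorname{lk}\tau$. Suppose that the largest absolute weight $m$ of a vertex is at least two. Choose a simplex $\eta$ of the disk, of largest dimension $p$, all of whose vertices have weight $\pm m$. Let $\eta'$ be its image. The link of $\eta$ is a $(k-p)$-sphere which maps to the part of $\operatorname{lk}(\tau\cup\eta')$ of absolute weight less than $m$. This part is a retract: multiply every other vertex by a suitable power of a fixed element of $\eta'$. As $\tau\cup\eta'$ has corank at least $3-p$, the sphere bounds a disk there. Replace the star of $\eta$ by the join of $\partial\eta$ with this disk. After finitely many such steps $m\leq1$. Finally, invert the vertices of weight $-1$.

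\medskip\noindent
\emph{Step 2: if $\tau\subset\tau'$ are null and $D=\tau'\setminus\tau$ has five elements, then every sphere of dimension at most one in $\cP(\tau')$ bounds in $\cP(\tau)$.}
For a cell $\kappa$ of $\cB(\tau')$ let $D_\kappa$ be the set of $d\in D$ such that no move of $\kappa$ multiplies by $d^{\pm1}$. It has at least three elements. The group $H_\kappa=\langle\bb\setminus D_\kappa\rangle$ is the same for all vertices $\bb$ of $\kappa$. Let $J_\kappa\subset\cP(\tau)$ be the join of the nonempty discrete sets
\[
\{dt\mid t\in H_\kappa,\ f(t)=1\},\qquad d\in D_\kappa.
\]
It is $1$-connected. For each vertex $\bb$ choose $t_\bb\in H_\bb$ of weight one, and let $s(\bb)$ be the simplex $\{dt_\bb\mid d\in D\}$.

To an edge $\kappa$ from $\bb$ to $\bb'$ assign a path in $J_\kappa$ from $s(\bb)$ to $s(\bb')$. Since $J_\kappa$ meets these simplices in faces, the path is unique up to homotopy with endpoints in the simplices. For the edges of a $2$-cell $\kappa$ we may use paths $(dt_\bb,d't_{\bb'})$ with distinct $d,d'\in D_\kappa$, and these lie in $J_\kappa$. As $\cB(\tau')$ is simply connected, every edge loop in it is therefore assigned a null-homotopic loop in $\cP(\tau)$.

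Let $(c_i)$ be an edge loop in $\cP(\tau')$. Choose bases $\bb_i\supset\tau'\cup\{c_{i-1},c_i\}$, and join $\bb_i$ to $\bb_{i+1}$ in $\cB(\tau'\cup\{c_i\})$. The assigned path lies in the link of $c_i$. Thus $(c_i)$ is homotopic in $\cP(\tau)$ to an assigned loop, so it is null-homotopic. Likewise, a vertex $c$ of $\cP(\tau')$ is adjacent to $s(\bb)$ whenever $\bb\supset\tau'\cup\{c\}$. So any two vertices of $\cP(\tau')$ are connected in $\cP(\tau)$.

\medskip\noindent
\emph{Step 3: $\cP(\tau)$ is connected if $\tau$ has corank at least eight.}
Let $\tau'\supset\tau$ be null with $j=|\tau'\setminus\tau|\leq5$. We show by downward induction on $j$ that any two vertices of $\cP(\tau')$ are connected in $\cP(\tau)$. For $j=5$ this is Step~2. For $j\leq4$ join them in $\cP^+(\tau')$, using Step~1. Insert a vertex of weight one between any two consecutive vertices of weight zero. Now both neighbors of a vertex $v$ of weight zero lie in $\cP(\tau'\cup\{v\})$, and the induction hypothesis applies.

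\medskip\noindent
\emph{Step 4: if $\tau$ is null and $|\tau|\leq5$, then every loop in $\cP(\tau)$ bounds in $\cP$.}
We again use downward induction, starting with Step~2. For $|\tau|\leq4$ fill the loop in $\cP^+(\tau)$. As in Step~1, remove first the triangles and then the edges all of whose vertices have weight zero. This is possible because $\cP(\tau')$ is always nonempty, and is connected for $|\tau'|\leq6$ by Step~3. The link of a remaining vertex $v$ of weight zero is a loop in $\cP(\tau\cup\{v\})$, which bounds in $\cP$ by induction.

The lemma is the case $\tau=\emptyset$ of Steps 3 and 4.
\end{proof}

For a vertex $c$ of $\cP$ let $\cH(c)$ be the subgraph of $\cH$ formed by the vertices and edges which can be written with $t=c$. For an edge $\{c,c'\}$ of $\cP$ put $d=c'c^{-1}$. Let $\cH(c,c')\subset\cH(c)$ consist of the vertices containing $d$ and of the edges with $d\in A_0$. This graph is symmetric in $c$ and $c'$, so it is also contained in $\cH(c')$.

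\begin{lemma}\label{lem:heights}
The graphs $\cH(c)$ and $\cH(c,c')$ are nonempty and connected. Every loop in $\cH(c)$ is null-homotopic in $\cH$.
\end{lemma}
\begin{proof}
A \emph{height} on a basis $\bb\ni c$ is an integer function $h$ on the letters other than $c^{\pm1}$ which satisfies $h(a^{-1})=h(a)+f(a)$. The elements
\[
a_h=c^{h(a)}\,a\,c^{-h(a^{-1})}
\]
generate a vertex $A(\bb,h)$ of $\cH(c)$. The heights on $\bb$ form a copy of $\ZZ^{n-1}$. Triangulate $\RR^{n-1}$ by the simplices $h,h+1_{E_1},\dots,h+1_{E_k}$, where $E_1\subset\dots\subset E_k$ are sets of coordinates. Adding $1_E$ to $h$ conjugates the generators indexed by $E$ by $c$. So $h\mapsto A(\bb,h)$ maps the $2$-skeleton simplicially to $\cH$, and the $1$-skeleton to $\cH(c)$.

Call $h$ \emph{level} for a move $a\to ab$ if $b=c^{\pm1}$ or $h(a^{-1})=h(b)$. We then define a height on the new basis by $h(ab)=h(a)$, keeping the values on the unchanged letters. Since $(ab)_h$ equals $a_h$ or $a_hb_h$, the vertex of $\cH$ does not change. The level heights span a connected subcomplex, which is carried isomorphically to the level heights for the reverse move.

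We \emph{lift} an edge path in $\cB(\{c\})$ to $\cH(c)$ as follows. Choose a level height for each move, and at each basis join the incoming to the outgoing height in the triangulation. The lift of a loop is well defined up to homotopy in $\cH$, since the sets of level heights are connected and $\RR^{n-1}$ is simply connected.

Every vertex of $\cH(c)$ has the form $A(\bb,0)$, where $\bb\setminus\{c\}$ is a basis of it. Every edge joins $A(\bb,0)$ to $A(\bb,1_E)$ for some such $\bb$. Two bases of the same vertex are connected by moves for which $0$ is level. Hence every loop in $\cH(c)$ is a lift. Lifting paths also shows that $\cH(c)$ is connected. For $\cH(c,c')$, note that $d$ is primitive in every vertex which contains it. Lift paths in $\cB(\{c,d\})$, using only heights with $h(d)=0$. Each move has a level height of this kind, so $\cH(c,c')$ is nonempty and connected.

It remains to show that the boundary of each $2$-cell of $\cB(\{c\})$ has a null-homotopic lift. If one height is level all the way around the cell, then there is a constant lift. For a triangle this requires $h(a^{-1})=h(b)$. For a pentagon it requires in addition $h(b^{-1})=h(e)$, and for a square $h(a'^{-1})=h(b')$. Here equations involving $c^{\pm1}$ are omitted. These equations can be solved except possibly for the squares with $a'=a^{-1}$ and $b'=b^{\pm1}\neq c^{\pm1}$.

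For such a square choose a letter $e\notin\{a^{\pm1},b^{\pm1},c^{\pm1}\}$. Across a pentagon, the move $a\to ab$ is homotopic to the path
\[
(a,e),\ (ae^{-1},e),\ (ae^{-1},eb),\ (ab,eb),\ (ab,e).
\]
Each of these four moves spans a square with left multiplication of the first entry by $b'^{-1}$, and none of these squares is exceptional. So the exceptional square is filled by two pentagons and four squares which were treated above.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:connected}]
The graphs $\cH(c)$ cover the $1$-skeleton of $\cH$. So $\cH$ is connected by Lemmas~\ref{lem:weightone} and~\ref{lem:heights}.

Given an edge loop $(c_i)$ in $\cP$, choose vertices $A_i\in\cH(c_i,c_{i+1})$ and join $A_{i-1}$ to $A_i$ in $\cH(c_i)$. By Lemma~\ref{lem:heights}, the free homotopy class of the resulting loop does not depend on the choices. For a triangle $\{c,c',c''\}$ of $\cP$, some vertex of $\cH(c)$ contains both $c'c^{-1}$ and $c''c^{-1}$. It lies in the graphs of all three sides. Hence the class only depends on the homotopy class of $(c_i)$, and it is trivial by Lemma~\ref{lem:weightone}.

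We show that every edge loop in $\cH$ arises in this way, up to backtracking. Suppose that two consecutive edges lie in $\cH(c)$ and $\cH(c')$ and meet in $A$. As $F=A*\langle c\rangle=A*\langle c'\rangle$ and the weights agree, $c'\in AcA$. Inserting intermediate vertices of $\cP$, we may assume that $c'=dc$ or $c'=cd$ with $d$ primitive in $A$. In the first case $A\in\cH(c,c')$. In the second case $cAc^{-1}\in\cH(c,c')$, and the edge from $A$ to $cAc^{-1}$ lies in both $\cH(c)$ and $\cH(c')$. We insert this edge and its reverse.
\end{proof}

\section{Small sets of relations}\label{s:small}

In this section we prove that $\IA_n$ is finitely presented.

\begin{defi}
A subset of $\cN$ is \emph{small} if it is contained in the normal closure of a finite subset of $\cN$.
\end{defi}

We have to show that $\cN$ is small. We first treat the orbit of one relation under one of the maps $\varphi_s$, using the action on $\cH$. The following lemma deals with the vertex stabilizers.

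For a finitely generated free group $A$, let $P(A)<A\times A$ be the group of pairs of homologous elements. It is finitely generated, namely by the diagonal and the pairs $(1,[a,b])$ with $a,b$ in a basis. A \emph{cover} is a finitely presented group $\Lambda$ with an epimorphism onto the Torelli group $\IA(A)$ of $A$. It acts diagonally on $A\times A$. Any two covers have a common quotient which is a cover, and $\IA(A)$ is the direct limit of the quotients of this kind of any given cover.

\begin{lemma}\label{lem:cover}
If $A$ has rank at least three, then $P(A)\rtimes\Lambda$ is finitely presented for some cover $\Lambda$.
\end{lemma}
\begin{proof}
We use the invariant $\Sigma^2(\Gamma)$ of a finitely presented group $\Gamma$. A ray of characters $\chi\colon\Gamma\to\RR$ belongs to it if, for some finite presentation, the part of the Cayley complex spanned by $\{\chi\geq0\}$ is $1$-connected. It is open in the sphere of characters. A normal subgroup with abelian quotient is finitely presented if and only if all nonzero characters vanishing on it belong to $\Sigma^2(\Gamma)$ \cite{Re88}. As in \cite{EH18}, we exploit the symmetry of the character sphere.

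Put $\Gamma_\Lambda=(A\times A)\rtimes\Lambda$. A character $\chi$ of $A$ defines the character $(u,v,\lambda)\mapsto\chi(u)-\chi(v)$ of $\Gamma_\Lambda$. Let $\Omega_\Lambda$ be the open set of rays of characters of $A$ for which the latter lies in $\Sigma^2(\Gamma_\Lambda)$. We need a cover for which $\Omega_\Lambda$ is the whole sphere.

If the cover $\Lambda'$ is a quotient of $\Lambda$, then $\Omega_\Lambda\subset\Omega_{\Lambda'}$. Indeed, the kernel is the normal closure of finitely many elements $r$ which centralize $A\times A$. Add these as relators. It suffices to see that each conjugate $grg^{-1}$ is killed by a new cell in the half-space. For this, multiply $g$ on the right by an element of $A\times A$ on which the character is large.

By compactness it is now enough to show that $\Omega=\bigcup_\Lambda\Omega_\Lambda$ is the whole sphere. Covers can be twisted by automorphisms of $A$, so $\Omega$ is invariant under $\GL(H_1(A;\ZZ))$. This group is transitive on rational rays. Every orbit accumulates at a rational ray, as one sees by iterating a transvection. Since $\Omega$ is open, it suffices to find one rational ray in $\Omega$.

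Let $b,a_1,a_2,\dots$ be a basis of $A$, and let $\chi$ be the exponent sum of $b$. The group $P_\chi=\{(u,v)\mid\chi(u)=\chi(v)\}$ has generators $\delta=(b,b)$, $l_i=(a_i,1)$, $m_k=(1,a_k)$, and defining relations
\[
[l_i,\delta^jm_k\delta^{-j}]=1\qquad(j\in\ZZ).
\]
Only finitely many further relations are needed to present $P_\chi\rtimes\Lambda$. Let $i\neq k$, and let $a$ be $a_i$ or $a_ka_i$. Then $\{a,a_k,b\}$ is a partial basis. So some $\lambda\in\Lambda$ fixes $a$ and $b$ and sends $a_k$ to $ba_kb^{-1}$. Impose the finitely many relations which say that $\lambda$ commutes with $(a,1)$ and $\delta$, that $\lambda m_k\lambda^{-1}=\delta m_k\delta^{-1}$, and that $(a,1)$ commutes with $m_k$. Conjugation by $\lambda^j$ shows that $(a,1)$ commutes with $\delta^jm_k\delta^{-j}$. Since $(a,1)$ is $l_i$ or $l_kl_i$, all the displayed relations follow. Hence $P_\chi\rtimes\Lambda$ is finitely presented, and $\chi\in\Omega_\Lambda$.
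\end{proof}

\begin{lemma}\label{lem:orbit}
For $s\in S$ and $r\in\cN$, the set $\{\varphi_s^j(r)\mid j\geq0\}$ is small.
\end{lemma}
\begin{proof}
The matrix $\bar s$ has the form $v\mapsto v+f(v)x$, where $f$ is an epimorphism to $\ZZ$ and $f(x)=0$. Let $Z=\IA_n\rtimes\langle s\rangle$, with projection $\chi\colon Z\to\ZZ$. This group acts on the complex $\cH$ defined by $f$. For any group mapping to $Z$ we denote the induced character by $\chi$ as well.

\medskip\noindent
\emph{Vertices.}
Let $F=A*\langle t\rangle$ define a vertex. The automorphisms preserving $f$ and $A$ form the group $(A\times A)\rtimes\Aut(A)$, where $(u,v)$ acts by $t\mapsto u^{-1}tv$. It surjects onto the stabilizer of $f$ in $\GL_n(\ZZ)$. Hence $\IA_n$ is transitive on vertices. The stabilizer $Z_A$ of $A$ in $Z$ is the direct limit of the groups
\[
V_\Lambda=\{(u,v)\in A\times A\mid[v]-[u]\in\ZZ x\}\rtimes\Lambda.
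\]
By Lemma~\ref{lem:cover} we may assume that $\ker(\chi|V_\Lambda)=P(A)\rtimes\Lambda$ is finitely presented for all $\Lambda$ in this system.

\medskip\noindent
\emph{Triangles.}
Consider the simplex defined by $A_0*A_1*A_2*\langle t\rangle$. For $\omega\in A_i$ define an automorphism as follows. It sends $t$ to $t\omega$. It acts by $a\mapsto\omega^{-1}a\omega$ on $A_1$ if $i=2$, and on $A_1*A_2$ if $i=0$. It is the identity on the other factors. This automorphism fixes each vertex of the simplex, and it acts on homology by $v\mapsto v+f(v)[\omega]$. A product of three such automorphisms lifts $\bar s$. So every simplex is fixed pointwise by an element of $Z$ with $\chi=1$.

\medskip\noindent
\emph{Edges.}
Let $e$ join $A=A_0*A_1$ to $A'=A_0*tA_1t^{-1}$. Bases of $A$ and of $A'$ are bases of the free $\ZZ[t^{\pm1}]$-module $H_1(\ker f)$, and the base change has determinant $\pm t^{\operatorname{rk}A_1}$. Hence no element of $Z$ inverts $e$.

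Let $\gamma$ preserve $f$, $A$ and $A'$, and write $\gamma(t)=utv$ with $u,v\in A$. It acts on the Bass--Serre tree of the HNN extension $A*\langle t\rangle$, fixing the vertex $A$. If $A_0\neq1$, the edges at $A$ of the minimal subtree of $A'$ are the $A_0$-translates of $[A,tA]$. If $A_0=1$, this subtree is the vertex $tA$. In both cases $u\in A_0$. Comparing vertex stabilizers in $A'$ gives $\gamma(A_0)=A_0$ and $\gamma(A_1)=v^{-1}A_1v$. These groups generate $A$, so $v\in A_1A_0$.

Thus the group of all such $\gamma$ maps to $\Aut(A_0)\times\Out(A_1)$. Its kernel $W$ is the product of four commuting groups of automorphisms, given by
\[
t\mapsto u^{-1}t;\qquad t\mapsto tp,\ a\mapsto p^{-1}ap;\qquad
t\mapsto t\omega;\qquad t\mapsto t\eta^{-1},\ a\mapsto\eta a\eta^{-1}.
\]
Here $u,p\in A_0$ and $\omega,\eta\in A_1$, the letter $a$ runs through $A_1$, and everything else is fixed. So $W\cap\IA_n$ is a quotient of $P(A_0)\times P(A_1)$, and it is finitely generated. The element $s_e$ with $\chi(s_e)=1$ constructed above lies in $W$. Since $W$ is normal, $s_e$ normalizes every subgroup of $Z_e\cap\IA_n$ which contains $W\cap\IA_n$. Hence every finite subset of the stabilizer $Z_e$ lies in a group $K_e\rtimes\langle s_e\rangle$ with $K_e<Z_e\cap\IA_n$ finitely generated. This group is a quotient of a finitely presented group $E_e$ for which $\ker(\chi|E_e)$ is finitely generated: keep only relations expressing the conjugates by $s_e^{\pm1}$ of the generators of $K_e$.

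\medskip\noindent
\emph{Approximation of $Z$.}
We claim that every homomorphism from a finitely presented group to $Z$ factors through a group $H$ such that $\ker(\chi|H)$ is finitely presented.

Let $\tilde Z$ be the group of lifts of elements of $Z$ to the universal cover of the $1$-skeleton of $\cH$. It is a multiple HNN extension of $Z_A$. It has a stable letter $g_e$ for each orbit of edges, with relations $g_e\alpha_e(\gamma)g_e^{-1}=\beta_e(\gamma)$ for $\gamma\in Z_e$. We may assume $\chi(g_e)=0$. By Proposition~\ref{prop:connected}, $Z$ is the quotient of $\tilde Z$ by the deck transformations defined by the boundaries of triangles. Each of them commutes in $\tilde Z$ with an element with $\chi=1$, namely with a lift of an element fixing the triangle.

Only finitely many generators and relations are needed to define the given homomorphism, and to prove that the triangle relators which it uses commute with such elements. For each of the finitely many edges involved, choose $E_e$ so that its image contains the elements of $Z_e$ involved. Choose $\Lambda$ so far along the direct system that $\alpha_e,\beta_e$ lift to homomorphisms $E_e\to V_\Lambda$, and that the required relations of $Z_A$ hold in $V_\Lambda$. Let $H$ be obtained from $V_\Lambda$ by adjoining these letters $g_e$, the relators
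\[
\rho_e(\gamma)=g_e\alpha_e(\gamma)g_e^{-1}\beta_e(\gamma)^{-1}\qquad(\gamma\in E_e),
\]
and the finitely many triangle relators. The homomorphism factors through $H$.

We compute $\ker(\chi|H)$ in three stages. First impose only the relators $\rho_e(s_e)$. They express the conjugates of $g_e$ by $\alpha_e(s_e)^{\pm1}$ in terms of $g_e$ and $\ker(\chi|V_\Lambda)$. By the Reidemeister--Schreier method, the kernel is then the free product of $\ker(\chi|V_\Lambda)$ and the free group on the $g_e$. Next impose $\rho_e(\gamma)$ for $\gamma\in\ker(\chi|E_e)$. This set of relators is invariant under conjugation by $\beta_e(s_e)$, and in the kernel it follows from the relators for a finite generating set. Finally, the conjugates of a triangle relator form a single conjugacy class of the kernel. This proves the claim.

Apply the claim to the group $\langle Y,s\mid r,\ sys^{-1}=\varphi_s(y)\ (y\in Y)\rangle$. We find that $L\to\IA_n$ factors through a finitely presented group $K$ in which all $\varphi_s^j(r)$ are trivial. The kernel of $L\to K$ is small. Indeed, $K\to\IA_n$ lifts to the quotient of $L$ by finitely many elements of $\cN$, and after adding finitely many more the composition $L\to K$ with this lift is the quotient map.
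\end{proof}

We now pass from powers to arbitrary words. The \emph{complexity} of a word in $S$ is the least number of powers of generators into which it can be cut. For a small normal subgroup $J$ of $L$, write $u\equiv_Jv$ if $\varphi_u$ and $\varphi_v$ induce homomorphisms $L\to L/J$ which differ by an inner automorphism of $L/J$. This is an equivalence relation on words, and it is preserved by right multiplication. Lemma~\ref{lem:orbit} has the following consequences, for every $\ell$.
\begin{enumerate}[(a)]
\item If $\Sigma$ is small, then so is the union of the sets $\varphi_u(\Sigma)$ over all $u$ of complexity at most $\ell$.
\item If $a,b$ are words with $\bar a=\bar b$, then there is a small $J$ such that $uav\equiv_Jubv$ for all $v$ and all $u$ of complexity at most $\ell$.
\end{enumerate}
For (b), note that $a\equiv_{J_0}b$ for some small $J_0$, and apply (a) to $J_0$.

A \emph{Steinberg word} over a commutative ring is a product of symbols $e_{ij}(a)$, $i\neq j$. A \emph{Steinberg move} replaces one side of one of the following relations by the other:
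\begin{gather*}
e_{ij}(0)=1,\qquad e_{ij}(a)e_{ij}(b)=e_{ij}(a+b),\\
e_{ij}(a)e_{kl}(b)=e_{kl}(b)e_{ij}(a)\quad(j\neq k,\ i\neq l),\\
e_{ij}(a)e_{jk}(b)=e_{ik}(ab)e_{jk}(b)e_{ij}(a)\quad(i\neq k).
\end{gather*}
Over $\ZZ$ we read $e_{ij}(a)$ as the $a$-th power of a fixed element of $S$ whose matrix is the elementary matrix with entry $1$ in position $(i,j)$. By transporting one letter at a time, a Steinberg move can be carried out by replacements of subwords of length at most three, through words whose complexity is larger only by a bounded amount. There are finitely many such replacements, and $\equiv_J$ is transitive. So (b) gives:
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item For each $\ell$ there is a small $J$ such that $u\equiv_Jv$ whenever $u$ is a Steinberg word with at most $\ell$ symbols and $v$ arises from $u$ by at most $\ell$ Steinberg moves.
\end{enumerate}
The subgroup $J$ does not depend on the size of the parameters of the symbols.

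\begin{lemma}\label{lem:seven}
If $|I|\leq7$, then $\cN\cap L_I$ is small.
\end{lemma}
\begin{proof}
We may assume $|I|=7$. As $n\geq15$, there are a disjoint copy $I'=\{i'\mid i\in I\}$ of $I$ and a further index $k$. For an integral $I\times I$ matrix $M$ put $U(M)=\prod e_{i'j}(M_{ij})$ and $U^-(M)=\prod e_{ij'}(M_{ij})$. For $M\in\SL(\ZZ^I)$ consider, as in Whitehead's lemma, the word
\[
W(M)=U(M)\,U^-(-M^{-1})\,U(M).
\]
Its matrix exchanges $\ZZ^I$ and $\ZZ^{I'}$.

Let $a=e_{pq}(\pm1)$ with $p,q\in I$. A bounded number of Steinberg moves gives $U(M)a=aU(M\bar a)$ and $U^-(M)a=aU^-(\bar a^{-1}M)$. Hence it gives $W(M)a=aW(M\bar a)$. Now write $a=[e_{pk}(\pm1),e_{kq}(1)]$. The symbols not involving $k$ normalize the products $\prod_ie_{ik}(v_i)$ and the products $\prod_ie_{ki}(v_i)$, and they act on these columns and rows by their matrices. So a bounded number of further moves gives
\[
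W(M)\,a=W(M\bar a)\,b,
\]
where $b$ only involves indices in $I'\cup\{k\}$. By \eqref{eq:support}, $\varphi_b$ is the identity on $L_I$.

By (b) and (c) there is therefore one small $J$ with the following property. For all $M$ and all $s\in S$ supported in $I$, the maps $\varphi_{W(M)}\varphi_s$ and $\varphi_{W(M\bar s)}$ induce conjugate homomorphisms $L_I\to L/J$. As $\varphi_s(L_I)\subset L_I$, induction shows that the same holds for $\varphi_{W(1)}\varphi_u$ and $\varphi_{W(\bar u)}$, for every word $u$ supported in $I$.

Apply Proposition~\ref{prop:rewrite} in rank seven. It shows that $\cN\cap L_I$ is normally generated by the elements $\varphi_u(r)$, where $u$ is supported in $I$ and $r$ lies in a finite set. The words $W(\bar u)$ have bounded complexity, so $\varphi_{W(1)}(\cN\cap L_I)$ is small by (a). Finally apply $\varphi_{W(1)^{-1}}$, and note that $\varphi_{W(1)^{-1}}\varphi_{W(1)}$ agrees with the identity modulo a small normal subgroup.
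\end{proof}

\begin{prop}\label{prop:fp}
For $n\geq15$ the group $\IA_n$ is finitely presented.
\end{prop}
\begin{proof}
We first show that for each $\ell$ there is $m$ with the following property. Every Steinberg word over $\ZZ$ with at most $\ell$ symbols and trivial matrix can be changed by at most $m$ moves into a word whose indices are at most four.

We use a compactness argument of the kind found in \cite{Mo07}. If the claim fails, a sequence of counterexamples defines a Steinberg word over an ultrapower $\ZZ^*$ of $\ZZ$. It represents an element of $K_2(n,\ZZ^*)$, the kernel of the map from the Steinberg group to $\SL_n(\ZZ^*)$. The ring $\ZZ^*$ has stable rank at most two, since this is a first order property of $\ZZ$. For commutative rings of stable rank at most two, the map $K_2(4,\cdot)\to K_2(n,\cdot)$ is surjective \cite{ST76,vdK76}. So finitely many moves change our word into one with indices at most four. By \L o\'s' theorem the same number of moves works for almost all members of the sequence, a contradiction.

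Let $z$ be a word supported in $\{1,2,3,4\}$ with $\bar z=1$. It represents the same automorphism as some $k\in L_{\{1,2,3,4\}}$. By \eqref{eq:support}, for each $y\in Y$ the relation $\varphi_z(y)^{-1}kyk^{-1}$ involves at most seven indices. By Lemma~\ref{lem:seven} there is thus one small $J$ with $z\equiv_J\emptyset$ for all such $z$. Combining this with (c), for each $\ell$ we get a small $J$ such that $w\equiv_J\emptyset$ for all Steinberg words $w$ with at most $\ell$ symbols and $\bar w=1$.

By the theorem of Carter and Keller \cite{CK83}, every $q\in Q$ is represented by a Steinberg word $\tau(q)$ with a bounded number of symbols. We take $\tau(1)=\emptyset$. Let $s\in S$, and let $e$ be the symbol with the same matrix. By (b), (c) and the previous paragraph, there is a small $J$, independent of $q$ and $s$, such that
\[
\tau(q)s\equiv_J\tau(q)e\equiv_J\tau(q)\,e\,\tau(q\bar s)^{-1}\tau(q\bar s)\equiv_J\tau(q\bar s).
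\]
Induction on the length gives $u\equiv_J\tau(\bar u)$ for every word $u$. By (a), the set of all $\varphi_u(r)$ with $r\in\cR$ is then small. It normally generates $\cN$ by Proposition~\ref{prop:rewrite}.
\end{proof}

\section{The Dehn function of the Torelli group}\label{s:dehn}

We can now prove our main result. Together with Proposition~\ref{prop:fp} it implies Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
Let $n\geq4$, and suppose that $\IA_n$ is finitely presented. Then $\IO_n$ is finitely presented, and both groups have Dehn function equivalent to $\ell\mapsto2^\ell$.
\end{theorem}

Recall the terminology. Given a finite presentation, the \emph{area} of a word representing the identity is the least number of conjugates of relators and their inverses whose product it is. The \emph{Dehn function} $\delta(\ell)$ is the largest area of such a word of length at most $\ell$. We write $\delta\preceq\delta'$ if $\delta(\ell)\leq C\delta'(C\ell+C)+C\ell+C$ for some $C$, and we call two functions \emph{equivalent} if each is bounded by the other in this sense. Up to equivalence, $\delta$ is independent of the presentation.

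For the lower bound we construct a map to the plane under which relators enclose bounded area. Write $a,b,c,t$ for $x_1,\dots,x_4$, and let $B<F$ be the group they generate. Define $\epsilon\colon B\to\{\pm1\}$ by $\epsilon(a)=-1$ and $\epsilon(b)=\epsilon(c)=\epsilon(t)=1$. The twisted homology $H_1(B;\ZZ_\epsilon)$ is free abelian with basis $[b],[c],[t]$. Put $V=H_1(B;\RR_\epsilon)$. Let $E<V$ be the plane spanned by $[b]$ and $[c]$, with the area form for which these span area one.

For $g\in G$ let $\Gamma_g$ be the core of the cover of the rose $R_g$ corresponding to $B$, without base point and with vertices of valence two suppressed. An element of $V$ is a twisted cycle on $\Gamma_g$, and its coefficient on each edge is defined up to sign. The sum of the squares of these coefficients is a positive definite integral quadratic form $q_g$ on $V$. Let $\pi(g)\in E$ be the $q_g$-orthogonal projection of $[t]$ to $E$. Both $q_g$ and $\pi(g)$ only depend on the outer class of $g$.

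\begin{lemma}\label{lem:area}
For each $D$ there is $C$ such that for all $g,g',g''\in G$ at mutual distance at most $D$, the triangle with vertices $\pi(g),\pi(g'),\pi(g'')$ has area at most $C$.
\end{lemma}
\begin{proof}
Up to isomorphism there are finitely many graphs of rank four with all valences at least three, and finitely many sign characters on each. So the determinant of $q_g$ in the basis $[b],[c],[t]$ is bounded. For $s\in S$ the roses $R_g,R_{gs}$ are collapses of one graph. Hence $\Gamma_g$ and $\Gamma_{gs}$ are forest collapses of one graph of rank four. Again there are finitely many such configurations up to isomorphism. It follows that $C^{-1}q_g\leq q_{g'}\leq Cq_g$ whenever $d(g,g')\leq D$.

By integrality, $\det(q_g|E)\geq1$. Therefore $q_g([t]-\pi(g))=\det q_g/\det(q_g|E)$ is bounded independently of $g$. By orthogonality,
\[
q_g(\pi(g)-\pi(g'))\leq q_g([t]-\pi(g'))\leq C\,q_{g'}([t]-\pi(g'))
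\]
is bounded, and the same holds for $g''$. So the triangle has bounded area with respect to $q_g$. Its area in $E$ is obtained by dividing by $\sqrt{\det(q_g|E)}\geq1$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $n\geq4$, and let $H$ be $\IA_n$ or $\IO_n$. If $H$ is finitely presented, then its Dehn function is at least exponential.
\end{lemma}
\begin{proof}
The map $\pi$ sends the vertices of a loop in $H$ to those of a closed polygon in $E$. Signed area is additive over the cells of a van Kampen diagram. So by Lemma~\ref{lem:area}, the signed area of the polygon is at most a constant times the area of the loop, in absolute value.

Consider the following elements of $\IA_n$, each of which fixes the basis elements not mentioned:
\[
\psi_1\colon b\mapsto b[a,c],\quad
\psi_2\colon c\mapsto c[a,b],\quad
\lambda\colon t\mapsto[a,b]t,\quad
\rho\colon t\mapsto t[a,b].
\]
The commutators $[a,b]=aba^{-1}b^{-1}$ and $[a,c]$ have classes $-2[b]$ and $-2[c]$ in $V$. Hence $\psi=\psi_1\psi_2$ fixes $[t]$ and acts on $E$ by the matrix
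\[
M=\begin{pmatrix}1&-2\\-2&5\end{pmatrix},
\]
whose eigenvalues are $3\pm2\sqrt2$. Both $\lambda$ and $\rho$ act trivially on $E$ and send $[t]$ to $[t]-2[b]$.

The automorphisms $\psi^k\lambda\psi^{-k}$ and $\psi^{-k}\rho\psi^k$ multiply $t$ on opposite sides by elements of $\langle a,b,c\rangle$, so they commute. Thus
\[
w_k=[\psi^k\lambda\psi^{-k},\ \psi^{-k}\rho\psi^k]
\]
is a loop of length $O(k)$ in $H$.

For $g\in\langle\psi,\lambda,\rho\rangle$ we have $q_g=q_1\circ g_*^{-1}$ and $g_*E=E$. As $[t]$ is $q_1$-orthogonal to $E$, this gives $\pi(g)=[t]-g_*[t]$. So $\pi(g\psi)=\pi(g)$, while $\pi(g\lambda)=\pi(g\rho)=\pi(g)+2g_*[b]$. Include $\psi,\lambda,\rho$ among the generators of $H$. Then the polygon of $w_k$ is a parallelogram with sides $2M^k[b]$ and $2M^{-k}[b]$. Its area is $4\,|\det(M^{2k}[b],[b])|$. Since $[b]$ is not an eigenvector of $M$, this grows like $(3+2\sqrt2)^{2k}$.
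\end{proof}

Automatic groups and $\mathrm{CAT}(0)$ groups are finitely presented and have at most quadratic Dehn function. So Lemma~\ref{lem:lower} excludes these properties for all $n\geq4$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of Lemma~\ref{lem:lower}, it remains to prove finite presentability of $\IO_n$ and the two upper bounds.

Enlarge the set $\cR$ of Proposition~\ref{prop:rewrite} to a finite set of defining relators for $\IA_n$. Let $C\geq1$ bound the areas of the words $\varphi_s(r)$ with $s\in S$ and $r\in\cR$. Then each $\varphi_s$ multiplies areas by at most $C$, so $\varphi_u(r)$ has area at most $C^{|u|}$. Proposition~\ref{prop:rewrite} now shows that a relation of length at most $2^R$, whose prefixes have norm at most $2^R$, has area $2^{O(R)}$. A relation of length $\ell$ satisfies these assumptions with $R=O(\ell)$. This is the upper bound for $\IA_n$.

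A finite presentation of $\IO_n$ is obtained by adding, for each $i$, a word in $Y$ which represents conjugation by $x_i$. Let $w$ be a word of length $\ell$ which is trivial in $\IO_n$. It represents conjugation by some $v\in F$. This automorphism has norm $2^{O(\ell)}$, so $|v|=2^{O(\ell)}$. Append to $w$ the product of $|v|$ new relators and their inverses which spells $v^{-1}$. The result is a relation of $\IA_n$ of length $2^{O(\ell)}$. Each new prefix is within bounded distance of conjugation by a prefix of $v$, so all prefixes have norm $2^{O(\ell)}$. By the previous paragraph this relation has area $2^{O(\ell)}$. Hence so does $w$ in $\IO_n$.
\end{proof}

\end{document}
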